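\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\1}{\mathbf 1}
\newcommand{\ii}{\mathrm i}
\newcommand{\sF}{\mathscr F}
\newcommand{\sR}{\mathscr R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\sA}{\mathsf A}
\newcommand{\low}{\mathrm{low}}
\newcommand{\bulk}{\mathrm{bulk}}
\newcommand{\tn}{T^{-\infty}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{1-stable fluctuations of the maximum\\ of a random multiplicative function}
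\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Let $f$ be a Steinhaus random multiplicative function and $V_\infty$ the associated mass of critical multiplicative chaos. By results of Harper, of Durkan and Pearce-Crump and of Verreault, the maximum below is $(\log\log R)^{1/2+o(1)}$. We find its limit law:
\[
\max_{1\le x\le R}\frac1x\Big|\sum_{n\le x}f(n)\Big|^2-V_\infty\sqrt{\log\log R}
\xrightarrow[R\to\infty]{}V_\infty\Big(\sqrt\pi\,\mathcal C+\frac{\log2}{\sqrt\pi}\Big),\quad\text{in law},
\]
where $\mathcal C$ is a standard Cauchy variable independent of $f$. This is the Darling--Erd\H os theorem for random multiplicative functions, with a Cauchy law in place of the Gumbel law. The proof adapts the barrier decomposition used by Maillard and Pain for branching Brownian motion.
\end{abstract}

\tableofcontents

\section{Introduction}

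This paper determines the limit law of the largest normalised partial sum of a random multiplicative function. These sums resemble a stationary Gaussian process, so one might expect a Gumbel law. However, the variance of that process is random. It has 1-stable fluctuations, and they dominate those of the Gaussian maximum.

\subsection{Definitions and results}

\paragraph{Definitions.}
A \emph{Steinhaus random multiplicative function} is a completely multiplicative function $f$ whose values at the primes are independent and uniform on the unit circle. Set
\[
S(x)=\sum_{n\le x}f(n),\qquad \cM(R)=\max_{1\le x\le R}\frac{|S(x)|^2}{x},\qquad F_y(s)=\prod_{p\le y}(1-f(p)p^{-s})^{-1}.
\]
With $y_k=\exp(e^k)$ and $\gamma_0$ Euler's constant, the \emph{mass} of the Euler product is
\[
\cW_k=\frac{e^{-\gamma_0-k}}{2\pi}\int_\R\frac{|F_{y_k}(\frac12+\ii\tau)|^2}{\frac14+\tau^2}\,d\tau .
\]

\paragraph{Background.}
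Harper \cite{H1} related $S$ to critical multiplicative chaos. Gorodetsky and Wong \cite[Corollary 1.2 and Theorem 1.3]{GW} proved that
\begin{equation}\label{GW}
\sqrt k\,\cW_k\xrightarrow[k\to\infty]{}V_\infty\quad\text{in probability, where }0<V_\infty<\infty\text{ a.s.}
\end{equation}
They also showed that $(\log\log x)^{1/4}S(x)/\sqrt x$ is asymptotically complex Gaussian with variance $V_\infty$.

The study of the large values of $S$ goes back to Wintner, Erd\H os and Hal\'asz. Harper \cite{H2} showed that, for any $A(x)\to\infty$, almost surely $|S(x)|\ge\sqrt x(\log\log x)^{1/4}/A(x)$ for arbitrarily large $x$. After work of Lau, Tenenbaum and Wu \cite{LTW} and Caich \cite{Ca}, the matching exponent in the upper bound was obtained by Durkan and Pearce-Crump \cite{DP} and by Verreault \cite{Ve}. The latter proves that, for every $\varepsilon>0$, almost surely
\begin{equation}\label{Ver}
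S(x)=O\big(\sqrt x(\log\log x)^{1/4}(\log\log\log x)^{1+\varepsilon}\big),
\end{equation}
and conjectures that the upper limit of $|S(x)|/(\sqrt x(\log\log x)^{1/4})$ is $\sqrt{V_\infty}$. For Rademacher functions, Buraczewski and Iksanov \cite{BI1,BI2} obtained laws of the iterated logarithm with random normalisations. These results leave the distribution of $\cM(R)$ open.

\paragraph{Main result.}
Let $\mathcal C$ be independent of $f$, with $\E e^{\ii\xi\mathcal C}=e^{-|\xi|}$.

\begin{thm}\label{main}
Jointly with $f$, we have the convergence in law
\[
\cM(R)-V_\infty\sqrt{\log\log R}\xrightarrow[R\to\infty]{}V_\infty\Big(\sqrt\pi\,\mathcal C+\frac{\log2}{\sqrt\pi}\Big).
\]
\end{thm}

The limit comes from the second-order term in \eqref{GW}, which we also identify.

\begin{thm}\label{mass}
Jointly with $f$, the variable $k\cW_k-\sqrt k\,V_\infty$ converges in law, as $k\to\infty$, to the limit in Theorem~\ref{main}.
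\end{thm}

\begin{rem}
For sums of independent variables, the corresponding maximum has a Gumbel limit, and its centering contains a term in $\log\log\log R$ \cite{DE}. Neither feature appears here. Our statements concern convergence in law and the Steinhaus model. We make no claim about almost sure upper limits or about the Rademacher model.
\end{rem}

\subsection{Motivations and comments}

Maillard and Pain \cite{MP1,MP2} proved that functionals of the front of branching Brownian motion have 1-stable fluctuations. For the critical additive martingale they obtained the Cauchy law suggested by Mueller and Munier \cite{MM}. Theorem~\ref{mass} is the arithmetic analogue of that result, and the constants agree after doubling time.\footnote{Our shift has the sign given by the characteristic function of the stable integral in \cite{MP2}. The corollary on the additive martingale there is printed with the opposite sign.}

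\paragraph{Proof ideas.}
The key idea is that of \cite{MP2}. Particles far above a barrier give a contribution that is concentrated by a second moment bound. The fluctuations come from the few particles that approach the barrier, and each of them is weighted by a function of the time at which it does so. That function,
\begin{equation}\label{R}
\sR(r)=(1-r)^{-1/2}\1_{r<1}-1,
\end{equation}
and the choice of a starting time $T^\alpha$ with $\alpha\in(1/3,1/2)$ are taken from \cite{MP2}.

Here the particles are the frequencies $\tau$, and there are two new difficulties. First, there is no branching property and no known expansion for the law of a single contribution. We show that the logarithm of the characteristic function is nearly additive over frequencies, and that its density solves the heat equation above the barrier. This is related to the method of Durrett and Liggett \cite{DL} for the smoothing transform.

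Second, we must compare $\cM(R)$ with the mass up to a relative error $o((\log\log R)^{-1/2})$. As in \cite{H2}, the conditional covariance of $S$ is a Fourier transform of the chaos. We make the Gaussian comparison through a Stein kernel, following \cite{Ch,NPV}. The mass has spikes, as it does for branching random walk \cite{AS}. A second barrier shows that they occupy too few frequencies to affect the maximum.

\subsection{Organization of the paper and notation}

Section~\ref{s2} sets up the decomposition and states two propositions. Section~\ref{s3} contains preliminary estimates. The first proposition is proved in Section~\ref{s4}. The second is prepared in Section~\ref{s5} and proved in Section~\ref{s6}, together with the theorems. The appendices contain a comparison lemma and three integrals.

Constants $C,c>0$ may change from line to line. We write $\tn$ for a deterministic quantity that is $O(T^{-A})$ for every $A$. Bounds are uniform over the stated ranges of indices. Integrals with no differential are over the frequency variable, $\check g(w)=\frac1{2\pi}\int g(\tau)e^{\ii\tau w}d\tau$, and $\cN$ is a standard normal variable.

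\section{Strategy of the proof}\label{s2}

\subsection{Decomposition of a Gaussian model near a barrier}

For a large integer $T$, put
\[
L=\log T,\quad \kappa=\lceil L^2\rceil,\quad\delta=e^{-\kappa},\quad a=3\kappa,\quad b=L^3,\quad \ell=\lceil\sqrt L\rceil,\quad T'=T^{10}.
\]
Let $B$ be a complex Brownian motion with $\E|B_u|^2=u$, independent of $(f(p))_{p\le y_\kappa}$. It will be coupled with the other values of $f$ in Lemma~\ref{coupling}. Set
\[
G_{j,k}(\tau)=\exp\int_{e^j}^{e^k}e^{-\ii\tau u}\frac{dB_u}{\sqrt u},\qquad K(\tau)=\frac{P}{s(s+P)},\quad s=\tfrac12+\ii\tau,\quad P=e^{T^{3/2}}.
\]
For integers $\kappa\le j\le2T'$, let $\sF_j$ be generated by $(f(p))_{p\le y_\kappa}$ and by $B$ on $[0,e^j]$, and define
\[
g_j=K\,F_{y_\kappa}(s)\,G_{\kappa,j},\quad \psi_j=\check g_j,\quad m_j=\frac{e^{-\gamma_0-j}}{2\pi}|g_j|^2,\quad X_j=j+a-\log m_j,
\]
\[
W_j=\int m_j,\qquad Z_j=\int m_jX_j,\qquad W_j^\low=\int m_j\1_{X_j\le b}.
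\]
Then $m_j(\tau)$ is a martingale. By Girsanov's theorem, under the probability tilted by this martingale, $X_j(\tau)$ is a random walk with steps $\sqrt2\cN$. We call this the \emph{many-to-one formula}.

Let $\cE_j$ be the event that $X_i(\tau)\ge0$ for all $\tau$ and all $i\le j$, and let $\cE=\cE_{2T'}$. We write
\[
A\prec u\quad\text{if}\quad\E[|A|\1_\cE]\le T^{o(1)}u .
\]

For a function $\phi$ and an $\sF_j$-measurable weight $\omega(\tau)$ with $|\omega|\le1$, put
\[
\Delta_j(\phi,\omega)=\int\omega\,m_{j+1}\phi(X_{j+1})-\E\Big[\int\omega\,m_{j+1}\phi(X_{j+1})\Bigm|\sF_j\Big].
\]
We omit $\omega$ when it equals 1. We split $\Delta_j=\Delta_j^\bulk+\Delta_j^\low$ according to whether $X_j(\tau)>b$ or $X_j(\tau)\le b$.

The functions $p_k(x)=\operatorname{erf}(x/(2\sqrt k))$ satisfy $p_{k+1}(x)=\E p_k(x+\sqrt2\cN)$. Hence, for deterministic $\omega$ and $t\le k$,
\begin{equation}\label{dec}
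\int\omega m_k=\int\omega m_t\,p_{k+1-t}(X_t)+\sum_{j=t}^{k-1}\Delta_j(p_{k-j},\omega)+\int\omega m_k(1-p_1(X_k)).
\end{equation}
On $\cE$, the last term has modulus at most $W_k^\low+\tn W_k$. With $\|\phi\|_*=\sup_x|\phi(x)|/(1+|x|)^3$, we have
\begin{equation}\label{pk}
\|p_k\|_*\le k^{-1/2},\qquad\|p_k-\mathrm{id}/\sqrt{\pi k}\|_*\le Ck^{-3/2}.
\end{equation}

\subsection{Main steps of the proof}

Let $t_0$ be the first element of $T+\kappa\mathbb Z$ above $T^{0.4}$.

\begin{prop}\label{P1}
For each $\xi\in\R$, in probability as $T\to\infty$,
\[
\E\big[e^{\ii\xi(TW_T-\sqrt{TT'}W_{T'})}\bigm|\sF_{t_0}\big]-\exp\Big(-V_\infty\Big(\sqrt\pi|\xi|-\ii\xi\frac{\log2}{\sqrt\pi}\Big)\Big)\to0 .
\]
\end{prop}

\begin{prop}\label{P2}
Let $T$ be the largest integer with $e^{T+\ell-3}\le\log R$. Then $\cM(R)-TW_T\to0$ in probability as $R\to\infty$.
\end{prop}

\section{Preliminary results}\label{s3}

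We use the Gaussian Poincar\'e inequality and the Maurey--Pisier inequality \cite[Theorem 2.2]{Pi}. The latter says that, for smooth functionals $\Phi_1,\dots,\Phi_N$ of a white noise, an independent copy $\dot B'$ of that noise and $q\ge1$,
\begin{equation}\label{pis}
\big\|\max_i|\Phi_i-\E\Phi_i|\big\|_q\le\tfrac\pi2\big\|\max_i|\langle\nabla\Phi_i,\dot B'\rangle|\big\|_q\le C_q\sqrt{\log2N}\,\big\|\max_i|\nabla\Phi_i|\big\|_q .
\end{equation}
Note also that $\E|G_{j,k}|^2=e^{k-j}$ and $\E|G_{j,k}|^q\le e^{C_q(k-j)}$.

\subsection{Coupling and moment bounds}

The next lemma is a variant of the Gaussian approximation of Saksman and Webb \cite{SW}.

\begin{lem}\label{coupling}
For large $T$, one can couple $f$ and $B$ so that, for $\kappa\le k\le2T'$ and $|\tau|\le e^{T^2}$,
\[
\E|F_{y_k}(s)-F_{y_\kappa}(s)G_{\kappa,k}(\tau)|^2\le e^{-T^{11}}.
\]
In particular, $\E|\cW_k-W_k|\le e^{-T}$.
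\end{lem}

\begin{proof}
Cut each $(e^j,e^{j+1}]$, $\kappa\le j<2T'$, into intervals $J$ of length comparable to $e^{-T^{13}}$. The variables $\sum_{\log p\in J}f(p)p^{-1/2}$ and $\int_Ju^{-1/2}dB_u$ are rotation invariant. By the prime number theorem, their variances differ by $O(\exp(-ce^{\kappa/2}))$. Lindeberg's replacement, applied to a smoothed Lipschitz test function, shows that the first is within Wasserstein distance $C(\sum_{p>y_\kappa}p^{-3/2})^{1/3}$ of a Gaussian with the same variance. So the two can be coupled at $L^1$ distance at most $e^{-T^{14}}$. Do this independently for each $J$, and complete $B$.

Freezing the phase $e^{-\ii\tau u}$ on each $J$ costs $O(|\tau|e^{-T^{13}}\sqrt k)$ in $L^2$, and prime powers cost $O(y_\kappa^{-1/2})$. Thus the logarithms of the two products differ by a variable $D$ with $\E|D|\le e^{-T^{12}}$. The products differ by at most $2\min(1,|D|)$ times the larger modulus, and their fourth moments are at most $e^{Ck}$. The Cauchy--Schwarz inequality gives the first claim. The second follows because $\int\big||K|^2-|s|^{-2}\big|\le C/P$.
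\end{proof}

\begin{lem}\label{mom}
Write $'$ for $\partial_\tau$. We have $\E W_j\le C$ and $\E\int|m_j'|\le Ce^j$. For $q\ge1$,
\begin{equation}\label{loc}
\E\int m_\kappa|X_\kappa|^q\le C_q\kappa^q,\qquad \E\int e^{|w|/e^j}|\psi_j(w)|^2dw\le Ce^j .
\end{equation}
If $j\ge2\kappa$, then $\E\int|m_j'|\1_{|X_j'|>be^j}\le\tn e^j$.
\end{lem}

\begin{proof}
Mertens' estimates give $\E|F_{y_\kappa}|^2\asymp e^\kappa$, $\E|F_{y_\kappa}'|^2\le Ce^{3\kappa}$ and $\E|F_{y_\kappa}|^4\le e^{C\kappa}$ on the critical line. Under the tilted law, $X_j'$ is therefore the sum of a bounded term, a term with second moment $O(e^{2\kappa})$, and a Gaussian with mean and standard deviation $O(e^j)$. Since $|m_j'|=m_j|X_j'|$, the bounds on $m_j'$ follow.

Under the tilted law, $\exp|\log(m_\kappa/\E m_\kappa)|$ has mean at most $e^{C\kappa}$. This gives the first part of \eqref{loc}, as $\int|K|^2|\log|K||^q\le C_q$. Finally, $g_j$ is holomorphic for $|\Im\tau|\le e^{-j}$, and there $\E|g_j|^2\le Ce^j|K|^2$. Shift the contour to $\Im\tau=\pm e^{-j}/2$ and apply Plancherel's theorem.
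\end{proof}

\subsection{Frequencies near the barrier}

Since $\sup m_j\le\int|m_j'|$, Markov's inequality gives $\P(\cE^c)\le CT'e^{-a}=\tn$.

Consider the walk with steps $\sqrt2\cN$ started from $x\ge0$. Let $\pi_j(x,y)$ be the probability that it stays nonnegative up to time $j$ and ends below $y$, and put $\pi_j(x)=\pi_j(x,b)$. Embed the walk in a Brownian motion. Up to time $2T'$, and outside an event of probability $\tn$, the two differ by at most $L^2$. The reflection principle then gives, for $y\ge L^2$,
\begin{equation}\label{ballot}
\pi_j(x,\infty)\le\frac{C(x+L^2)}{(1+j)^{1/2}},\qquad\pi_j(x,y)\le\frac{C(x+L^2)y^2}{(1+j)^{3/2}},\qquad\sum_j\pi_j(x)\le Cb^2 .
\end{equation}
The last bound holds because, from any point of $[0,b]$, the walk is negative after $\lceil b^2\rceil$ steps with probability at least $c$. By the many-to-one formula and \eqref{loc},
\begin{equation}\label{low}
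\E[\1_{\cE_j}W_j]\le T^{o(1)}j^{-1/2},\qquad\E\Big[\1_{\cE_j}\int m_j\1_{X_j\le y}\Big]\le T^{o(1)}y^2j^{-3/2}.
\end{equation}

\begin{lem}\label{inc}
\begin{enumerate}
\item[(i)] If $|\phi|+|\phi'|\le A(1+|x|)^q$ with $q\in\{0,1\}$, then
\[
\E[|\Delta_j(\phi,\omega)|^2\mid\sF_j]\le CA^2\int|\omega|^2m_je^{a-X_j}(1+|X_j|)^{2q}.
\]
If $A\le T^C$, then $\E[|\Delta_j^\bulk(\phi,\omega)|^2\mid\sF_j]\le\tn W_j$. This last bound also holds for the maximum over $e^{CT}$ weights $\omega$.
\item[(ii)] There is a variable $\zeta_j$ such that $|\Delta_j^\low(\phi,\omega)|\le\|\phi\|_*\zeta_j$ for all $\phi,\omega$, and $\E[\zeta_j\mid\sF_j]\le T^{o(1)}W_j^\low$ on $\cE_j$. In particular, $\zeta_j\prec j^{-3/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider the gradient of $\Delta_j$ with respect to the noise on $[e^j,e^{j+1}]$. By Plancherel's theorem, its squared norm is at most
\[
Ce^{-j}\int|\omega|^2m_{j+1}^2(|\phi|+|\phi'|)^2(X_{j+1}).
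\]
As $e^{-j}m_j=e^{a-X_j}$, part (i) follows from the Poincar\'e inequality and \eqref{pis}. For (ii), let $\zeta_j$ be the sum of $\int\1_{X_j\le b}\,m_{j+1}(1+|X_{j+1}|)^3$ and its conditional expectation given $\sF_j$.
\end{proof}

\begin{lem}\label{rate}
For $T^{1/3}\le k\le k'\le2T'$, we have $\sqrt{\pi k}\,W_k-Z_k\prec k^{-1/2}$ and $Z_{k'}-Z_k\prec k^{-1/2}$. Consequently,
\[
\P\big(|\sqrt k\,\cW_k-V_\infty|>k^{-1/3}\big)\to0 .
\]
\end{lem}

\begin{proof}
We have $Z_{j+1}-Z_j=\Delta_j(\mathrm{id})\prec j^{-3/2}$, which gives the second bound. For the first, apply \eqref{dec} with $t=\kappa$. By \eqref{pk}, the norm $\|\sqrt{\pi k}\,p_{k-j}-\mathrm{id}\|_*$ is $O(j/k)$ for $j\le k/2$ and $O(\sqrt{k/(k-j)})$ otherwise. Summing against $j^{-3/2}$ gives $O(k^{-1/2})$. The initial and final terms are $\prec1/k$.

Now take $T=k$ and use Lemma~\ref{coupling}. For fixed $c>0$, the probability that $|\sqrt k\,\cW_k-\sqrt{2k}\,\cW_{2k}|>ck^{-1/3}$ is at most $k^{-1/6+o(1)}$. Sum along $k,2k,4k,\dots$ and use \eqref{GW}.
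\end{proof}

\begin{lem}\label{fourier}
For $\kappa\le t<T$, the maximum of $|\int m_Te^{\ii\tau d}|$ over integers $d$ with $e^{t+b}\le|d|\le e^{T+2}$ is $\prec\sum_{j=t}^{T-1}j^{-3/2}(T-j)^{-1/2}$.
\end{lem}

\begin{proof}
Use \eqref{dec} with $\omega=e^{\ii\tau d}$. Integration by parts bounds the first term by $Ce^{-t-b}\int|m_t'|$, whose mean is $\tn$. Lemma~\ref{inc} and \eqref{low} bound the other terms.
\end{proof}

\section{Fluctuations of the mass: proof of Proposition~\ref{P1}}\label{s4}

Let $M_k=e^{-k}|G_{0,k}|^2$ be built from a new Brownian motion. This is a stationary field with mean 1. By scaling, given $\sF_t$, the sequence $(W_{t+k})_k$ has the law of $(\int wM_k)_k$, where $w(\tau)=e^{a-X_t(e^{-t}\tau)}$.

Call $\sA=\sum_{k=0}^{T'}c_kM_k$ \emph{admissible} if $\Re c_k\ge0$ for all $k$ and $\sum|c_k|\le T^7$. For such $\sA$, define
\[
U_\sA(x)=\frac1\mu\,\E\Big[1-\exp\Big(-e^{a-x}\int_0^\delta\sA\Big)\Big],\quad\text{where }\mu=\delta e^{a-x},\qquad H_\sA=\sum_kc_kp_{k+1}.
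\]
Both functions are bounded by $T^7$.

\subsection{Additivity over frequencies}

\begin{lem}\label{add}
If $\sA$ is admissible and $0\le w\le e^{-b}$, then
\[
\Big|\E\exp\Big(-\int w\sA\Big)-\exp\Big(-\int w\,U_\sA(a-\log w)\Big)\Big|\le\tn\big(\|w\|_1+\|w\|_{TV}\big).
\]
\end{lem}

\begin{proof}
Both terms are $T^7$-Lipschitz in $w\in L^1$. So we may assume that $w$ is constant on the cells $I$ of the partition $\delta\mathbb Z$. By stationarity, the second term is then $\exp(-\sum_I\E[1-e^{-z_I}])$, where $z_I=\int_Iw\sA$.

Let $\mathscr G$ be generated by the noise on $[1,e^{3\kappa}]$. For $k>3\kappa$, the field $\log G_{3\kappa,k}$ can be realised as a moving average of a complex white noise in $\tau$, independent of $\mathscr G$. Its kernel is bounded by $Ce^{-3\kappa/2}/|\tau|$. Truncate the kernel to $|\tau|\le\delta^2$ and renormalise $M_k$ to have mean 1. The discarded part has variance $O(\delta)$, so $M_k(\tau)$ changes by $O(\sqrt\delta)$ in $L^1$. Also remove a margin $\delta^2$ at both ends of each cell. These changes cost $\tn\|w\|_1$ in both terms, and they make the $z_I$ independent given $\mathscr G$.

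Let $\eta_I=\E[1-e^{-z_I}\mid\mathscr G]$ and $M^*=\sum_{k\le3\kappa}M_k$. Then $|1-\eta_I|\le1$, $\Re\eta_I\ge0$ and $|\eta_I|\le T^7\int_IwM^*$. Taylor's formula gives
\[
\Big|\E\prod_I(1-\eta_I)-e^{-\sum_I\E\eta_I}\Big|\le\sum_I\E|\eta_I|^2+\operatorname{Var}\Big(\sum_I\eta_I\Big).
\]
As in Lemma~\ref{inc}, the squared gradient of $\sum_I\eta_I$ is at most $T^C\int w^2(M^*)^2$. So both terms on the right are at most $e^{C\kappa}\|w\|_2^2\le e^{C\kappa-b}\|w\|_1$.
\end{proof}

\begin{lem}\label{heat}
Let $\sA=\sum_{k\ge\kappa}c_kM_k$ be admissible and $\sA^-=\sum c_kM_{k-\kappa}$. For $x\ge3b$,
\[
U_\sA(x)=\E\,U_{\sA^-}(x+\sqrt{2\kappa}\,\cN)+O(\tn).
\]
\end{lem}

\begin{proof}
Condition on the noise on $[1,e^\kappa]$ and rescale. Then $e^{a-x}\int_0^\delta\sA$ has the law of $\int w\sA^-$, with $w(\tau)=\mu M_\kappa(\delta\tau)\1_{[0,1]}(\tau)$. We have $\E[\|w\|_1+\|w\|_{TV}]\le C\mu$. Under the tilted law, $a-\log w$ is distributed as $x+\sqrt{2\kappa}\,\cN$. Hence replacing $w$ by $w\wedge e^{-b}$ costs $\tn\mu$. Apply Lemma~\ref{add} and linearise the exponential, whose argument is at most $T^7e^{-b}$ in modulus.
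\end{proof}

\subsection{Contribution of a single cell}

\begin{lem}\label{cell}
Let $\sA,\sA'$ be admissible. Write $\sA-\sA'=\sum c_kM_k$ and $H_j=\sum_{k\ge j}c_kp_{k+1-j}$. For $b\le x\le T^2$,
\[
\big|(U_\sA-H_\sA)(x)-(U_{\sA'}-H_{\sA'})(x)\big|\le\tn+T^{o(1)}\sum_{j\ge0}\pi_j(x)\big(\|H_{j+1}\|_*+|c_j|\big).
\]
\end{lem}

\begin{proof}
In this proof, use the notation of Section~\ref{s2} for the field $m_k=e^{a-x}M_k\1_{[0,\delta]}$, $k\ge0$, for which $X_0=x$ and $\E W_k=\mu$. Identity \eqref{dec} and Lemma~\ref{inc} still apply, now with $\E[\1_{\cE_j}W_j^\low]\le\mu\pi_j(x)$. Since $\E\sup m_k\le Ce^{a-x+k}$, we have $\P(\cE^c)\le CT'e^{-x}=\tn\mu$.

Let $y=\int m_0\sA'$. By \eqref{dec}, $\int m_0\sA=y+A_1+A_2$, where
\[
A_1=\mu H_0(x)+\sum_j\Delta_j^\bulk(H_{j+1}),\qquad\E|A_1|^2\le\tn\mu,
\]
and $\E[|A_2|\1_\cE]$ is at most $\mu$ times the claimed bound.

Extend $\Theta(z)=1-e^{-z}$ from $\Re z\ge-1$ to a bounded function on $\mathbb C$ with two bounded real derivatives. We may then discard $A_2$. Moreover,
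\[
\Theta(y+A_1)-\Theta(y)=A_1+O\big(|A_1|^2+|A_1|\min(1,|y|)\big).
\]
As $\E\min(1,|y|)^2\le T^7\mu$, the error has mean $O(\tn\mu)$. Finally, $\E A_1=\mu(H_\sA-H_{\sA'})(x)$.
\end{proof}

For $|\Im z|\le\pi/2$, put
\[
\Lambda_k(z)=\delta^{-1}e^{z-a}\,\E\Big[1-\exp\Big(-e^{a-z}\sqrt{\pi k}\int_0^\delta M_k\Big)\Big].
\]
This function is continuous, bounded by $\sqrt{\pi k}$, and holomorphic inside the strip. If $\Re\gamma\ge0$ and $\gamma\ne0$, then
\begin{equation}\label{scal}
U_{\gamma\sqrt{\pi k}M_k}(x)=\gamma\,\Lambda_k(x-\log\gamma).
\end{equation}
Lemma~\ref{cell} with $\sA'=0$, together with \eqref{ballot}, gives
\begin{equation}\label{crude}
\Lambda_k(z)=z+O(T^{o(1)})\qquad\text{for }T'/2\le k\le T',\quad b\le\Re z\le T^2 .
\end{equation}
We now sharpen this near the level $x_*=T^{1/40}$.

\begin{lem}\label{const}
There is a constant $c_T=O(T^{o(1)})$ such that $\Lambda_{T'}(z)=z+c_T+O(T^{-0.018})$ whenever $|z-x_*|\le2b$ and $|\Im z|\le\pi/2$.
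\end{lem}

\begin{proof}
Let $t$ be the first multiple of $\kappa$ above $x_*^{3/2}$, and put $k=T'-t$ and $\lambda=\sqrt{T'/k}$. Iterate Lemma~\ref{heat} $t/\kappa$ times. The walk leaves $[x_*/2,2x_*]$ with probability $\tn$, so
\[
\Lambda_{T'}(z)-z=\E D(z+\sqrt{2t}\,\cN)+O(\tn),\qquad D(z)=\lambda\Lambda_k(z-\log\lambda)-z .
\]
By Cauchy's theorem, the expectation equals $\int_\R D(y)\varphi(y-z)\,dy$, where $\varphi$ is the density of $\sqrt{2t}\,\cN$. By \eqref{crude}, $D=O(T^{o(1)})$ on $[x_*/2,2x_*]$, and the rest of the line contributes $O(\tn)$. Since $\int|\varphi(y-z)-\varphi(y-x_*)|\,dy\le Cb\,x_*^{-3/4}$, the claim follows with $c_T=\Lambda_{T'}(x_*)-x_*$.
\end{proof}

\subsection{Summing along the barrier}

Fix $\xi\ne0$. For $t\in T+\kappa\mathbb Z$ with $t_0\le t\le2T^2$, put
\[
\sA_t=-\ii\xi\big(TM_{T-t}\1_{t\le T}-\sqrt{TT'}M_{T'-t}\big),\qquad D_t=U_{\sA_t}-H_{\sA_t}.
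\]

\begin{lem}\label{Ut}
For $2x_*\le x\le T^{0.21}$,
\[
U_{\sA_{t_0}}(x)=x\Big(|\xi|-\ii\xi\frac{\log2}\pi+O(T^{-1/60})\Big)+O(T^{o(1)}x_*).
\]
\end{lem}

\begin{proof}
By \eqref{pk}, $H_{\sA_{t_0}}(x)=O(x(t_0+x^2)/\sqrt T)=O(xT^{-0.08})$. So it is enough to estimate $D_{t_0}$.

\emph{Heat equation.} At $t=T$, the term $-\ii\xi TM_0$ adds $-\ii\xi T+O(\tn)$ to both $U$ and $H$ on $[b,\infty)$, so we may drop it from $D_T$. Lemma~\ref{heat} then gives, for all $t$ and all $x\ge3b$,
\begin{equation}\label{harm}
D_t(x)=\E D_{t+\kappa}(x+\sqrt{2\kappa}\,\cN)+O(\tn).
\end{equation}

\emph{Boundary values.} Recall \eqref{R}, and set
\[
\gamma_t=-\ii\xi\sqrt{T/\pi}\,\sR(t/T),\qquad\Phi(t)=\gamma_t(c_T-\log\gamma_t).
\]
For $|x-x_*|\le b$, apply Lemma~\ref{cell} to $\sA_t$ and $\sA'=\gamma_t\sqrt{\pi T'}M_{T'}$. Their difference consists of two parts. The first is $\ii\xi\sqrt{TT'}(M_{T'-t}-M_{T'})$, which contributes $O(1)$ to the bound. The second is present only if $q=T-t>0$, and equals $-\ii\xi T(M_q-\sqrt{T'/q}\,M_{T'})$. For this part, \eqref{pk} shows that $\|H_{j+1}\|_*$ is
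\[
O\big(T(j+1)q^{-3/2}\big),\qquad O\big(T(q-j)^{-1/2}\big),\qquad O\big(Tq^{-1/2}\sqrt{T'/(T'-j)}\big)
\]
for $j\le q/2$, for $q/2<j<q$ and for $q\le j<T'$, respectively. By \eqref{ballot}, it contributes $O(T^{o(1)}x_*T/q)$. With \eqref{scal} and Lemma~\ref{const}, we obtain
\begin{equation}\label{bdry}
D_t(x)=\Phi(t)+O\Big(|\gamma_t|T^{-0.018}+T^{o(1)}x_*\Big(1+\frac{T\1_{t<T}}{T-t}\Big)\Big).
\end{equation}
Also, $|D_t|\le T^{1/2+o(1)}$ on $[b,T^2]$ when $t>T$, by Lemma~\ref{cell} with $\sA'=0$.

\emph{Optional stopping.} Start a Brownian motion of variance 2 from $x$ at time $t_0$. Its hitting time $\rho$ of $x_*$ has density
\[
\frac{d}{2\sqrt\pi}(t-t_0)^{-3/2}e^{-d^2/(4(t-t_0))},\qquad d=x-x_*.
\]
Let $\bar\rho$ be the first element of $T+\kappa\mathbb Z$ after $\rho\wedge T^2$, and use \eqref{harm} up to $\bar\rho$. The event $\rho>T^2$ contributes $O(dT^{-1/2+o(1)})$. Otherwise the position at $\bar\rho$ is within $b$ of $x_*$, except with probability $\tn$. The errors in \eqref{bdry} have mean $O(dT^{-0.018}+T^{o(1)}x_*)$.

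It remains to compare $\E[\Phi(\bar\rho)\1_{\rho\le T^2}]$ with $\frac d{2\sqrt\pi}\int_0^\infty\Phi(t)t^{-3/2}dt$. The ranges $t\le T^{0.8}$, $|t-T|\le T^{0.8}$ and $t\ge T^2$ contribute $O(dT^{-0.1+o(1)})$ to each. Elsewhere, the density equals $\frac d{2\sqrt\pi}t^{-3/2}(1+O(T^{-0.3}))$, and rounding the time changes $\Phi$ by $O(|\gamma_t|T^{-0.7})$. By Appendix~\ref{appB}, $\int\sR(r)r^{-3/2}dr=0$, so the unknown constant $c_T$ cancels. The same appendix gives
\[
\frac1{2\sqrt\pi}\int_0^\infty\Phi(t)\frac{dt}{t^{3/2}}=\frac{\ii\xi}{2\pi}\int_0^\infty\sR\Big(\log|\sR|-\frac{\ii\pi}2\operatorname{sgn}(\xi\sR)\Big)\frac{dr}{r^{3/2}}=|\xi|-\ii\xi\frac{\log2}\pi.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P1}]
Let $w$ be the profile at time $t_0$, and replace it by $\tilde w=w\wedge e^{a-2x_*}$. By \eqref{ballot} and \eqref{low}, this changes $TW_T$ and $\sqrt{TT'}W_{T'}$ by $\prec\sqrt T\,x_*^3\,t_0^{-3/2}\le T^{-1/40}$.

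By Lemma~\ref{mom}, $\E[\|\tilde w\|_1+\|\tilde w\|_{TV}]\le C$. So Lemma~\ref{add} shows that the conditional characteristic function is
\[
\exp\Big(-\int\tilde w\,U_{\sA_{t_0}}(a-\log\tilde w)\Big)+o(1)
\]
in probability. By \eqref{loc} and the many-to-one formula, the frequencies with $X_{t_0}>T^{0.21}$ contribute $O(\tn)$ in mean. For the others we use Lemma~\ref{Ut}. Since $x_*W_{t_0}\prec T^{-0.1}$, the integral equals $Z_{t_0}(|\xi|-\ii\xi\log2/\pi+o(1))+o(1)$. Finally, $Z_{t_0}-\sqrt\pi\,V_\infty\to0$ in probability by Lemmas~\ref{coupling} and~\ref{rate}.
\end{proof}

\section{The partial sums given the small primes}\label{s5}

In this section, $r$ is an integer in $[T/L^8,T]$. Let $\mathcal V_r=[e^{r+\ell-4},e^{r+\ell-1}]$, and let $\mathcal G_r$ be the set of multiples of $1/\lceil e^b\rceil$ in $\mathcal V_r$. With $G=G_{r,r+\ell}$, define for $g\in L^1\cap L^2$
\[
Y_g(v)=\frac1{2\pi}\int g\,(G-1)\,e^{\ii\tau v}.
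\]
The gradient of $Y_g(v)$ is $u\mapsto u^{-1/2}(gG)\check{\ }(v-u)$ on $[e^r,e^{r+\ell}]$. Its squared norm is at most $Ce^{-r}\int|gG|^2$.

Let $\chi$ be the trapezoid equal to 1 for $|w|\le\kappa e^r$ and to 0 for $|w|\ge2\kappa e^r$. Define $\Pi$ by $(\Pi g)\check{\ }=\chi\check g$. This operator is a contraction on $L^2$ and is bounded on every $L^p$. For an $\sF_r$-measurable set $A$ of frequencies, write $Y_r^A=Y_{\Pi(g_r\1_A)}$, and put $Y_r=Y_r^\R$.

\subsection{Reduction to a grid}

We use the interpolation lemma of \cite[Lemma 2.3]{LTW}, whose Steinhaus version is proved in \cite[Section 2.4]{Ve}. It gives $c_0>0$ such that, for the test points $x_i=\lfloor\exp(i^{c_0})\rfloor$, almost surely
\[
\max_{x_{i-1}<x\le x_i}|S(x)-S(x_{i-1})|=O(\sqrt{x_i}/\log x_i).
\]

\begin{lem}\label{red}
With probability tending to 1, for all $r$,
\[
\max_{v\in\mathcal G_r}\Big|\frac{S(e^v)}{e^{v/2}}-Y_r(v)\Big|\le\frac1T,\qquad\sup_{e^{r+\ell-3}\le v\le e^{r+\ell-1}}\frac{|S(e^v)|}{e^{v/2}}\le\max_{\mathcal G_r}|Y_r|+\frac1T .
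\]
\end{lem}

\begin{proof}
Let $\mathcal T$ consist of $\mathcal G_r$ and the points $\log x_i\in\mathcal V_r$, so that $|\mathcal T|\le e^{CT}$. We make four approximations. Each has an error whose maximum over $\mathcal T$ has mean $\tn$.

First, for $x=e^v\le y_{r+\ell}$, Perron's formula gives
\[
\sum_{n\le x}f(n)\big(1-(n/x)^P\big)=\frac{\sqrt x}{2\pi}\int F_{y_{r+\ell}}(s)Ke^{\ii\tau v}.
\]
By orthogonality, the left side differs from $S(x)$ by at most $(x/P+1)^{1/2}$ in $L^2$. Lemma~\ref{coupling} and the decay of $K$ then allow us to replace $e^{-v/2}S(e^v)$ by $\psi_{r+\ell}(v)=\psi_r(v)+Y_{g_r}(v)$.

Second, we discard $\psi_r(v)$. Let $r'=r-\lceil2L\rceil$. Shifting the contour to $\Im\tau=e^{-r'}/2$ gives $\E\sup_{v\ge e^r}|\psi_{r'}(v)|\le e^{CT-T^2/2}$. Next, $\psi_{r'}=\E[\psi_r\mid\sF_{r'}]$. The squared gradient of $\psi_r(v)$ in the noise on $[e^{r'},e^r]$ is at most $Ce^{-r'}\int_{w\ge e^{r+\ell-5}}|\psi_r|^2dw$. This has mean $\tn$ by \eqref{loc}, so \eqref{pis} applies.

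Third, we move $v$ to the nearest point of $\mathcal G_r$. The squared gradient of the change is at most $Ce^{-r}\int|g_rG|^2\min(1,\tau^2e^{-2b})$, which has mean $\tn$.

Fourth, we replace $g_r$ by $\Pi g_r$, using \eqref{loc} and \eqref{pis} once more. The interpolation lemma extends the upper bound from test points to all $v$.
\end{proof}

\subsection{Comparison with a Gaussian process}

Let $\cE_r'\in\sF_r$ be the event that $\cE_r$ holds, $W_r\le T$ and $\int_{|w|>\kappa e^r}|\psi_r|^2dw\le e^r\sqrt\delta$. By Doob's inequality and \eqref{loc}, these events hold for all $r$ with probability tending to 1. In the rest of this section we work on $\cE'_r$, conditionally on $\sF_r$. Put
\[
\sigma_A^2=\int_Am_r,\qquad\sigma_{A,\low}^2=\int_Am_r\1_{X_r\le b}.
\]

\emph{Covariance.} We have $\E[Y_r^A(v)Y_r^A(v')]=0$. With $\phi=\chi\cdot(g_r\1_A)\check{\ }$,
\[
\E\big[Y_r^A(v)\overline{Y_r^A(v')}\big]=\int\phi(v-z)\overline{\phi(v'-z)}\,\nu(z)\,dz,\qquad\nu=\sum_{k\ge1}\frac1{k!}\big(u^{-1}\1_{[e^r,e^{r+\ell}]}\big)^{*k}.
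\]
For $v\in\mathcal V_r$, only $z\in[e^{r+\ell-5},e^{r+\ell}]$ matters. There $e^r\nu(z)$ is Buchstab's function at $u=ze^{-r}$, which equals $e^{-\gamma_0}+O(e^{-u})$ \cite[Chapter III.6]{Te}. Hence, on $\mathcal V_r$,
\begin{equation}\label{cov}
\E|Y_r^A(v)|^2\le\sigma_A^2+\tn,\qquad\E\big[Y_r(v)\overline{Y_r(v')}\big]=\int m_re^{\ii\tau(v-v')}+O(\tn).
\end{equation}

A centred random vector $\mathsf Y$ has \emph{Stein kernel} $\Gamma$ if $\E[\mathsf Y_ih(\mathsf Y)]=\sum_j\E[\Gamma_{ij}\partial_jh(\mathsf Y)]$ for all smooth $h$ with bounded gradient. In that case $\E\Gamma$ is its covariance matrix.

\begin{lem}\label{stein}
Let $\mathsf Y_i=\Re(\omega_iY_r^A(v_i))$ for $i\le e^{CT}$, with $|\omega_i|=1$ and $v_i\in\mathcal V_r$. Then $\mathsf Y$ has a Stein kernel such that, for every $q$,
\[
\big\|\max_{i,j}|\Gamma_{ij}-\E\Gamma_{ij}|\big\|_q\le e^{C_q\ell}\sigma_{A,\low}^2+\tn .
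\]
\end{lem}

\begin{proof}
Let $G^\theta=\exp(\theta\log G)$ and $\psi_g^\theta=(gG^\theta)\check{\ }$. Write $G-1=\int_0^1G^\theta\log G\,d\theta$. Gaussian integration by parts does not act on $G^\theta$, which is holomorphic in the noise. It yields $\Gamma_{ij}=\frac12\Re(\omega_i\bar\omega_j\mathcal K_{ij}(g,g))$, where $g=\Pi(g_r\1_A)$ and
\[
\mathcal K_{ij}(g,\tilde g)=\int_0^1d\theta\int_{e^r}^{e^{r+\ell}}\psi_g^\theta(v_i-u)\,\overline{\psi_{\tilde g}^1(v_j-u)}\,\frac{du}u .
\]
Split $g=g^\low+g^\bulk$ by inserting $\1_{X_r\le b}$ and $\1_{X_r>b}$ inside $\Pi$. By the Cauchy--Schwarz inequality, $\max_{i,j}|\mathcal K_{ij}(g^\low,g^\low)|$ has $L^q$ norm at most $e^{C_q\ell}\sigma_{A,\low}^2$.

For the other three terms, we use \eqref{pis}. The gradient of the inner integral, at the point $z$, has two terms. Each is $z^{-1/2}$ times a correlation of one function $\psi$ with the other multiplied by the weight $u^{-1}\1_{[e^r,e^{r+\ell}]}$. By M.~Riesz's theorem, this weight is a Fourier multiplier on $L^4$ of norm $O(e^{-r})$. By Plancherel's theorem and H\"older's inequality, the squared gradient is therefore at most
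\[
Ce^{-3r}\|gG^\theta\|_{L^4(\R)}^2\|\tilde gG\|_{L^4(\R)}^2 .
\]
Now $e^{-3r}\int|g^\bulk|^4\le Ce^{a-b}W_r$, and $e^{-3r}\int|g^\low|^4\le Ce^aW_r$ on $\cE_r$. So these three terms contribute $\tn$.
\end{proof}

\begin{lem}\label{upper}
Let $u_A^2=(r+2b)(\sigma_A^2+T^{1/100}\sigma_{A,\low}^2+T^{-2})$. Then $\E(\max_{\mathcal G_r}|Y_r^A|-u_A)_+\le\tn$.
\end{lem}

\begin{proof}
Let $(v_i,\omega_i)$ run over $\mathcal G_r$ and the $T$-th roots of unity, which loses a factor $1+O(T^{-2})$ in the modulus. Apply Lemma~\ref{comp}(i) with $\lambda=\kappa$ and $4\eta=T^{1/100}\sigma_{A,\low}^2+T^{-3}$. The variances are bounded by \eqref{cov}, and $\log N+\lambda\le r+3b/2$. The error $\epsilon$ there is $\tn$, by Lemma~\ref{stein} with $q$ arbitrarily large.
\end{proof}

A narrow band of frequencies has smaller entropy, which gives a better bound.

\begin{lem}\label{narrow}
If $A$ lies in an interval of length $e^{t-r}$, with $t\ge\ell$, then $\E\max_{\mathcal G_r}|Y_r^A|\le Ce^{\ell/2}\sqrt t\,\sigma_A$. This holds also outside $\cE_r'$.
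\end{lem}

\begin{proof}
Let $\tau_0$ lie in that interval, $g=\Pi(g_r\1_A)$ and $\psi(w)=e^{-\ii\tau_0w}(gG)\check{\ }(w)$. By the first inequality in \eqref{pis}, it is enough to bound the supremum of the conditionally Gaussian process $e^{-\ii\tau_0v}\langle\nabla Y_g(v),\dot B'\rangle$. Put
\[
\mathcal L^2=e^{-r}\big(\|\psi\|_2^2+e^{2(r-t)}\|\psi'\|_2^2\big).
\]
The process has variance $O(\mathcal L^2)$, and its derivative has variance $O(e^{2(t-r)}\mathcal L^2)$. By Dudley's bound, its supremum over $\mathcal V_r$ has conditional mean $O(\sqrt{t+\ell}\,\mathcal L)$. Finally, $\E\mathcal L^2\le Ce^\ell\sigma_A^2$, because $|\chi|\le1$ and $|\chi'|\le e^{-r}$.
\end{proof}

\section{Proof of the main results}\label{s6}

By \eqref{GW} and Lemma~\ref{coupling}, we may assume that $1/L\le\sqrt TW_T\le L$.

\subsection{Lower bound on the maximum}

\begin{lem}\label{lower}
With probability tending to 1, $|Y_T(v)|\ge\sqrt{TW_T}-T^{-0.26}$ for some $v\in\mathcal G_T$ with $v\le e^{T+\ell-3}$.
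\end{lem}

\begin{proof}
Let $d_1=\lceil\exp(\lceil T^{0.4}\rceil+b)\rceil$ and $d_2=\lceil\exp(T-\lceil T^{0.9}\rceil+b)\rceil$. By Lemma~\ref{fourier} and \eqref{low}, with probability tending to 1, we have $W_T^\low\le T^{-1.4}$ and, for integers $|d|\le e^{T+2}$,
\[
\Big|\int m_Te^{\ii\tau d}\Big|\le T^{-0.69}\ \text{ if }|d|\ge d_1,\qquad\Big|\int m_Te^{\ii\tau d}\Big|\le T^{-1.04}\ \text{ if }|d|\ge d_2 .
\]
Condition on $\sF_T$ on this event and on $\cE_T'$. Put
\[
\mathsf Y_{k,i}=\Re Y_T\big(\lceil e^{T+\ell-4}\rceil+2kd_2+id_1\big),\qquad0\le k<N_2=\lfloor e^T/d_2\rfloor,\quad0\le i<\lfloor d_2/d_1\rfloor .
\]
The number $N$ of these variables satisfies $\log N=T-O(T^{0.4})$.

We compare them with the Gaussian vector
\[
\mathsf Z_{k,i}=\sigma\big(\sqrt\varrho\,\cN_k+\sqrt{1-\varrho}\,\cN_{k,i}\big),\qquad\sigma^2=\tfrac12W_T-T^{-1.03},\quad\varrho\,\sigma^2=T^{-0.68},
\]
where the normal variables are independent. By \eqref{cov} and Lemma~\ref{stein}, Lemma~\ref{comp}(ii) applies with $\eta=T^{-1.1}$, $\beta=T^2$ and $\epsilon=\tn$. So $\E\max\mathsf Y\ge\E\max\mathsf Z-O(1/T)$.

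Let $u=\sqrt{2\log N}$. The number of $k$ with $\cN_k\ge\sqrt\varrho\,u$ is binomial with mean at least $N_2N^{-\varrho}/T$. This mean is at least $\exp(T^{0.9}/2)$, since $\varrho\le T^{-0.17}$. So, except with probability $\tn$, those values of $k$ provide at least $N^{1-\varrho}/(2T)$ variables $\cN_{k,i}$. Their maximum has mean at least $\sqrt{1-\varrho}\,u-O(L/u)$. Therefore $\E\max\mathsf Z\ge\sigma(u-O(L/u))$, and
\[
\E\max\mathsf Y\ge\sqrt{TW_T}-T^{-0.27}.
\]
Lemma~\ref{upper} gives $\E(\max\mathsf Y-\sqrt{TW_T})_+\le T^{-0.27}$. Hence $\E|\max\mathsf Y-\sqrt{TW_T}|\le3T^{-0.27}$, and Markov's inequality concludes the proof.
\end{proof}

\subsection{Upper bound on the maximum}

\begin{lem}\label{all}
With probability tending to 1, $\max_{\mathcal G_r}|Y_r|\le\sqrt{TW_T}+T^{-0.3}$ for all $r\in[T/L^8,T]$.
\end{lem}

\begin{proof}
First suppose that $T-r\le T^{0.4}$. Since $W_{j+1}-W_j=\Delta_j(1)$, the maxima over these $r$ of $|W_r-W_T|$ and of $W_r^\low$ are $\prec T^{-1.1}$. Lemma~\ref{upper} with $A=\R$ gives the claim.

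Split the remaining $r$ into $O(L)$ ranges $D\le T-r\le2D$, with $D\ge T^{0.4}$. Fix one range, and put
\[
t_*=\lceil T^{1/20}\rceil,\qquad\varepsilon=DT^{-3/2},\qquad e^{a-h}=\varepsilon T^{-1/10},
\]
so that $a\le h\le b-1$. The level $h$ is a second barrier. Call an interval $I$ of the partition $e^{-j}\mathbb Z$ \emph{heavy at time $j$} if $\inf_IX_j<h$. Let $\mathcal H_r$ be the union of the intervals that are heavy at some time $j\in[r-t_*,r]$, and let $A_r=\R\setminus\mathcal H_r$.

\emph{Step 1: the heavy intervals.} Let $\Theta_j$ be the sum of $\sup_Ie^{-j}m_j$ over the intervals heavy at time $j$. Apply the inequality $\sup_I\tilde m\le e^j\int_I\tilde m+\int_I|\tilde m'|$ to $\tilde m=(m_j-e^{j+a-h-1})_+$. This gives
\[
\Theta_j\le C\int\1_{X_j\le b}\,m_j\,(1+e^{-j}|X_j'|).
\]
So $\E[\1_{\cE_j}\Theta_j]\le T^{-3/2+o(1)}$, by Lemma~\ref{mom} and \eqref{low}. For $I$ heavy at time $j\le r$,
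\[
\E[\sigma_I\mid\sF_j]\le\big(\sup_Ie^{-j}m_j\big)^{1/2}\le e^{(h-a)/2}\sup_Ie^{-j}m_j .
\]
Partition $\mathcal H_r$ into subsets of heavy intervals and apply Lemma~\ref{narrow} to each. Every time $j$ serves at most $t_*+1$ values of $r$, so
\begin{equation}\label{heavy}
\sum_r\max_{\mathcal G_r}|Y_r^{\mathcal H_r}|\prec t_*^{3/2}e^{(h-a)/2}\varepsilon\le CT^{-0.075}\,DT^{-3/4}.
\end{equation}

\emph{Step 2: the remaining mass is concentrated.} Put
\[
H_j^r=p_{r+1-j}+3T^{1/100}(p_{r+1-j}-p_{r-j+b^2}),\qquad N_r=\int m_{r-t_*}H^r_{r-t_*}(X_{r-t_*}).
\]
These functions are nonnegative on $[0,\infty)$, and $H_r^r(x)\ge1+T^{1/100}\1_{x\le b}-\tn$ for $x\ge a$. Let $\rho(\tau)$ be the first $j\ge r-t_*$ with $X_j(\tau)<h$. Then $\rho>r$ on $A_r$. Stopping each frequency at $\rho$, we get on $\cE$
\[
\sigma_{A_r}^2+T^{1/100}\sigma_{A_r,\low}^2\le N_r+Q_r+\tn W_r,\qquad Q_r=\sum_{j=r-t_*}^{r-1}\Delta_j(H_{j+1}^r,\1_{\rho>j}\1_{\cE_j}).
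\]
By Lemma~\ref{inc}(i) and \eqref{low}, $\sum_r\E Q_r^2\le T^{1/50+o(1)}e^{a-h}t_*\varepsilon$. Hence $\max_r|Q_r|\prec\varepsilon T^{-0.015}$.

\emph{Step 3: comparison of $N_r$ with $W_T$.} Expand both quantities from time $\kappa$, as in \eqref{dec}. Up to terms $\prec T^{1/100-1}$,
\[
\max_r|\sqrt rN_r-\sqrt TW_T|\le\sum_{j<T}n_j\zeta_j,\qquad n_j=\max_r\big\|\sqrt r\,H^r_{j+1}\1_{j<r-t_*}-\sqrt T\,p_{T-j}\big\|_* .
\]
Let $J=\max(T-4D,\,T/(2L^8))$. By \eqref{pk},
\[
n_j\le T^{1/2+o(1)}\times\begin{cases}(Dj/T+T^{1/100})(T-j)^{-3/2}&\text{if }j\le J,\\ t_*^{-1/2}+(T-j)^{-1/2}&\text{if }j>J.\end{cases}
\]
As $\zeta_j\prec j^{-3/2}$, the total is $\prec\sqrt D/T+T^{1/100-1}+D/(T\sqrt{t_*})$, which is $O(\sqrt T\,\varepsilon T^{-1/40})$.

\emph{Conclusion.} By Steps 2 and 3 and Markov's inequality, with probability tending to 1, for all $D$ and $r$,
\[
u_{A_r}^2\le(r+2b)\big(\sqrt{T/r}\,W_T+\varepsilon T^{-1/100}\big)\le TW_T\Big(1-\frac D{4T}\Big).
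\]
Thus $u_{A_r}\le\sqrt{TW_T}-DT^{-3/4}/(8\sqrt L)$, and this deficit dominates \eqref{heavy}. Since $Y_r=Y_r^{A_r}+Y_r^{\mathcal H_r}$, Lemma~\ref{upper} completes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{P2} and of the theorems}

\begin{proof}[Proof of Proposition~\ref{P2}]
We have $e^{T+\ell-3}\le\log R<e^{T+\ell-1}$. By \eqref{Ver} with $\varepsilon=1/2$, the maximum of $|S(x)|^2/x$ over $\log\log x\le T/L^8+\ell$ is almost surely $O(\sqrt T/L)$. This is negligible compared with $TW_T\sim V_\infty\sqrt T$. Lemmas~\ref{red}, \ref{lower} and~\ref{all} then give
\[
\big|\sqrt{\cM(R)}-\sqrt{TW_T}\big|\le2T^{-0.26}
\]
with probability tending to 1. Multiply by $\sqrt{\cM(R)}+\sqrt{TW_T}=O(T^{1/4}\sqrt L)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mass}]
By Lemmas~\ref{coupling} and~\ref{rate}, the difference between $T\cW_T-\sqrt TV_\infty$ and $TW_T-\sqrt{TT'}W_{T'}$ tends to 0 in probability. Let $\Psi$ be a bounded function of finitely many $f(p)$. It is $\sF_{t_0}$-measurable for large $T$, so Proposition~\ref{P1} gives
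\[
\E\big[\Psi\,e^{\ii\xi(T\cW_T-\sqrt TV_\infty)}\big]\to\E\big[\Psi\,e^{-V_\infty(\sqrt\pi|\xi|-\ii\xi\log2/\sqrt\pi)}\big].
\]
By density in $L^1$, this holds for every bounded measurable function $\Psi$ of $f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Combine Proposition~\ref{P2}, Lemma~\ref{coupling} and Theorem~\ref{mass}, and note that $\sqrt{\log\log R}-\sqrt T=O(\ell/\sqrt T)\to0$.
\end{proof}

\appendix

\section{A comparison lemma}

Part (ii) below is the Sudakov--Fernique interpolation of \cite{Ch}, applied with a Stein kernel as in \cite{NPV}.

\begin{lem}\label{comp}
Let $\mathsf Y\in\R^N$ have Stein kernel $\Gamma$, and let $\eta>0$. Put $\Xi=\max_{i,j}|\Gamma_{ij}-\E\Gamma_{ij}|$ and $\epsilon=\E(\Xi-\eta)_+$.
\begin{enumerate}
\item[(i)] Let $\lambda>0$, $\sigma^2\ge\max_i\E\mathsf Y_i^2+2\eta$ and $\beta=\sqrt{2(\log N+\lambda)}/\sigma$. Then
\[
\E(\max\mathsf Y-\beta\sigma^2)_+\le e^{-\lambda}/\beta+\beta\epsilon .
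\]
\item[(ii)] Let $\mathsf Z$ be a centred Gaussian vector with $\E(\mathsf Z_i-\mathsf Z_j)^2+4\eta\le\E(\mathsf Y_i-\mathsf Y_j)^2$ for $i\ne j$. Then, for every $\beta>0$,
\[
\E\max\mathsf Y\ge\E\max\mathsf Z-\beta^{-1}\log N-\beta\epsilon .
\]
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $h(x)=\log(1+e^x)$, so that $0\le h''\le h'\le1$. Put
\[
\Phi_t=\log\sum_ie^{t\beta\mathsf Y_i-t^2\beta^2\sigma^2/2}-\log N-\lambda,
\]
and let $q_i$ be the probability weights proportional to $e^{t\beta\mathsf Y_i}$. Then
\[
\frac d{dt}\E h(\Phi_t)=t\beta^2\,\E\Big[h'(\Phi_t)\Big(\sum_iq_i\Gamma_{ii}-\sigma^2\Big)-(h'-h'')(\Phi_t)\sum_{i,j}q_iq_j\Gamma_{ij}\Big].
\]
Since $\E\Gamma$ is positive semidefinite, the bracket is at most $2(\Xi-\eta)_+$. Hence $\E h(\Phi_1)\le e^{-\lambda}+\beta^2\epsilon$. It remains to note that $h(\Phi_1)\ge\beta(\max\mathsf Y-\beta\sigma^2)_+$.

(ii) Take $\mathsf Z$ independent of $(\mathsf Y,\Gamma)$, and let $\Phi(y)=\beta^{-1}\log\sum_ie^{\beta y_i}$. With $q_i=\partial_i\Phi$ evaluated at $\sqrt t\,\mathsf Y+\sqrt{1-t}\,\mathsf Z$,
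\[
\frac d{dt}\E\Phi(\sqrt t\,\mathsf Y+\sqrt{1-t}\,\mathsf Z)=\frac\beta4\,\E\sum_{i\ne j}q_iq_j\big(\Gamma_{ii}+\Gamma_{jj}-\Gamma_{ij}-\Gamma_{ji}-\E(\mathsf Z_i-\mathsf Z_j)^2\big)\ge-\beta\epsilon .
\]
Conclude with $\max y\le\Phi(y)\le\max y+\beta^{-1}\log N$.
\end{proof}

\section{Parameters of the limit}\label{appB}

These integrals also appear in \cite{MP2}. Substituting $\sR(r)=2w$ on $(0,1)$ gives, for small $\theta$,
\[
\int_0^1\sR(r)^{1+\theta}\frac{dr}{r^{3/2}}=2^\theta\int_0^\infty\frac{w^{\theta-1/2}\,dw}{(1+w)^{3/2}}=2^\theta\,\mathrm B(\tfrac12+\theta,1-\theta),
\]
where $\mathrm B$ is the Beta function. At $\theta=0$, the value is $2$ and the derivative is $-2\log2$. Since $\sR=-1$ on $[1,\infty)$, we obtain
\[
\int_0^\infty\sR\,\frac{dr}{r^{3/2}}=0,\qquad\int_0^\infty|\sR|\,\frac{dr}{r^{3/2}}=4,\qquad\int_0^\infty\sR\log|\sR|\,\frac{dr}{r^{3/2}}=-2\log2 .
\]

\end{document}
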